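\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\tor}{\mathfrak t}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathsf H}
\newcommand{\vv}{\mathrm v}
\newcommand{\Mo}{M^\circ}
\newcommand{\Po}{P^\circ}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
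\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grad}{grad}

\title{Weighted almost K\"ahler metrics: existence and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\omega)$ be a compact symplectic manifold of dimension at least four, with a Hamiltonian action of a torus, possibly trivial. We solve the existence problem for invariant almost K\"ahler metrics with prescribed weighted scalar curvature, or prescribed weighted Ricci form, for all positive weights. A solution exists if and only if a uniform stability inequality holds on the moment polytope. In particular, every such $(M,\omega)$ carries a compatible metric of constant Hermitian scalar curvature, and every closed $2$-form in $2\pi c_1(M,\omega)$ is the Chern--Ricci form of a compatible metric. We also compute the infimum of the Calabi functional.
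\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fujiki \cite{Fuj} and Donaldson \cite{Don97} showed that scalar curvature is a moment map on the space of all almost complex structures compatible with a symplectic form. Lahdili \cite{Lah} extended this picture to the \emph{weighted} scalar curvature, which gathers many canonical metrics into one equation.

For integrable structures the existence problem is now well understood. Di Nezza, Jubert and Lahdili \cite{DJL1} extended the estimates of Chen and Cheng \cite{CC} to log-concave weights, and existence under coercivity followed in \cite{DJL2,HL}. Jubert and Pan \cite{JP} removed log-concavity. Yau--Tian--Donaldson correspondences are proved in \cite{BJ,Tru}, among other works.

These arguments use K\"ahler potentials, so they do not apply on a general symplectic manifold, where the problem was posed in \cite{Don97}; see also the survey \cite{AD}. To our knowledge, solutions there were known only in special situations: toric manifolds and toric bundles \cite{Don02,Lej,ACGT11,Leg}, homogeneous spaces \cite{DV}, and perturbation or gluing constructions starting from K\"ahler metrics, as in \cite{Ver}. This paper gives a necessary and sufficient condition for every compact symplectic manifold of dimension at least four, every Hamiltonian torus and every weight.

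\subsection{The weighted almost K\"ahler problem}
Let $(M,\omega)$ be compact and connected, of dimension $2n\ge4$. Let $\T$ be a torus of dimension $r\ge0$ acting effectively, with moment map $\mu:M\to\tor^*$ and moment polytope $P=\mu(M)$. We fix a basis $(\xi_a)$ of $\tor$, with $\omega(\xi_a,\cdot)=-d\mu^a$.

Let $\J$ be the space of smooth $\T$-invariant almost complex structures compatible with $\omega$. Each $J\in\J$ defines the metric $g_J=\omega(\cdot,J\cdot)$ and the matrix-valued function $H_J=(g_J(\xi_a,\xi_b))$. The \emph{Chern--Ricci form} $\Ric(J)\in2\pi c_1(M,\omega)$ is the curvature form of the canonical Hermitian connection on the anticanonical bundle. The \emph{Hermitian scalar curvature} is $\Scal(J)=2\Lambda\Ric(J)$, where $\Lambda$ is the trace with respect to $\omega$.

Fix a weight $\vv\in C^\infty(P,\R_{>0})$, and write $\vv$ also for $\vv(\mu)$. As in \cite{Lah,DJL1}, set
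\begin{align*}
\Ric_\vv(J)&=\Ric(J)-\tfrac12dd^c_J\log\vv,\qquad
\Delta_{J,\vv}u=\vv^{-1}\dv(\vv\grad_Ju),\\
\Scal_\vv(J)&=\vv\Scal(J)-2\Delta_J\vv+\langle H_J,\Hess\vv\rangle .
\end{align*}
Given an invariant smooth function $s$, or an invariant closed $2$-form $\rho$, we look for $J\in\J$ with
\[
\Scal_\vv(J)=s,\qquad\text{or}\qquad\Ric_\vv(J)=\rho .
\]
The first equation with $s=\mathrm w(\mu)$ is the weighted cscK equation. The following cases are included:
\begin{enumerate}
\item[(a)] $\vv=1$ and $s$ constant: constant Hermitian scalar curvature \cite{Don97};
\item[(b)] $\vv=1$ and $s$ affine in $\mu$: extremal almost K\"ahler metrics \cite{Lej};
\item[(c)] $\vv=\ell^{1-2n}$ and $s=c\,\ell(\mu)^{-1-2n}$, with $\ell>0$ affine: the almost K\"ahler version of the Einstein--Maxwell equation \cite{AM};
\item[(d)] $\vv=1$ and $\rho=\lambda\omega$: Hermitian--Einstein, or special, almost K\"ahler metrics \cite{AD,DV};
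\item[(e)] $\rho=\omega$: almost K\"ahler $\vv$-solitons.
\end{enumerate}

\subsection{Main results and strategy of the proof}
For $Y\in C^\infty(P,\tor)$ with Jacobian $DY$, put
\begin{equation}\label{e:E}
\E_J(Y):=\int_M\vv\,\langle H_J,DY(\mu)\rangle=-\int_M\vv\,Y_a(\mu)\,\Delta_{J,\vv}\mu^a .
\end{equation}
We call $Y$ \emph{monotone} if the symmetric part of $DY$ is nonnegative. Then $\E_J(Y)\ge0$, and a change of $J$ alters this number by a bounded factor. For $f\in C^\infty(P)$, put
\[
\F_s(f):=\int_M\big(\Scal_\vv(J)-s\big)f(\mu)+\E_J(df).
\]
This does not depend on $J$ (Corollary \ref{c:nec}). When $M$ is toric and $s=\mathrm w(\mu)$, it is the weighted form of Donaldson's functional \cite{Don02,Lah}.

\begin{mainthm}\label{t:A}
Let $s$ be an invariant smooth function. There is $J\in\J$ with $\Scal_\vv(J)=s$ if and only if there is $\delta>0$ such that
\begin{equation}\label{e:stabA}
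\F_s(f)\ge\delta\,\E_J(df)\qquad\text{for all convex }f\in C^\infty(P).
\end{equation}
\end{mainthm}

In \eqref{e:stabA}, and in \eqref{e:stabB} below, $J$ is any reference structure. The condition therefore involves only $(M,\omega,\T)$, $\vv$ and $s$. Applied to affine $f$, it says that the Futaki invariant vanishes. For a circle action it reduces to the positivity of one explicit function on an interval (Corollary \ref{c:circle}). In the toric case, with $s=\mathrm w(\mu)$, Theorem \ref{t:A} also follows from the K\"ahler theory \cite{Leg,DJL2,JP}.

Next let $\rho\in2\pi c_1(M,\omega)$ be an invariant closed form. Write $\rho=\Ric_\vv(J)+d\beta$ with $\beta$ invariant, and define $\nu:M\to\tor^*$ by
\begin{equation}\label{e:nu}
\nu^a:=-\tfrac12\Delta_{J,\vv}\mu^a+\beta(\xi_a).
\end{equation}
This map depends only on $\rho$ (Corollary \ref{c:nec}).

\begin{mainthm}\label{t:B}
There is $J\in\J$ with $\Ric_\vv(J)=\rho$ if and only if there is $\delta>0$ such that
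\begin{equation}\label{e:stabB}
\int_M\vv\,\langle\nu,Y(\mu)\rangle\ge\delta\,\E_J(Y)\qquad\text{for all monotone }Y\in C^\infty(P,\tor).
\end{equation}
\end{mainthm}

When no symmetry is imposed there is no obstruction. We obtain the symplectic analogue of the Calabi conjecture.

\begin{maincor}\label{c:C}
Let $(M,\omega)$ be any compact connected symplectic manifold of dimension at least four.
\begin{enumerate}
\item Every closed $2$-form in $2\pi c_1(M,\omega)$ is the Chern--Ricci form of a compatible $J$. In particular, if $2\pi c_1(M,\omega)=\lambda[\omega]$, then some compatible $J$ has $\Ric(J)=\lambda\omega$.
\item There is a compatible $J$ of constant Hermitian scalar curvature.
\end{enumerate}
In each case the solutions are $C^0$-dense among all compatible almost complex structures.
\end{maincor}

If $[\omega]=2\pi c_1(M,\omega)$, we normalize $\mu$ so that it equals the map $\nu$ attached to $\rho=\omega$. The next statement is an almost K\"ahler counterpart of the theorem of Wang and Zhu \cite{WZ}, for tori of any dimension.

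\begin{maincor}\label{c:D}
Assume $[\omega]=2\pi c_1(M,\omega)$. There is $J\in\J$ with $\Ric_\vv(J)=\omega$ if and only if $\int_M\vv\,\mu=0$. This holds for exactly one weight of the form $\vv(x)=e^{\langle x,\xi\rangle}$, $\xi\in\tor$.
\end{maincor}

Our last result measures how far the scalar equation is from being solvable. Lower bounds of this kind are due to Donaldson \cite{Don05} in the K\"ahler case and to Keller and Lejmi \cite{KL} in the almost K\"ahler case. Sz\'ekelyhidi \cite{Sze} studied their sharpness for toric manifolds.

\begin{mainthm}\label{t:E}
For every invariant smooth function $s$,
\[
\inf_{J\in\J}\|\Scal_\vv(J)-s\|_{L^2}
=\sup\big\{-\F_s(f)\ :\ f\in C^\infty(P)\text{ convex},\ \|f(\mu)\|_{L^2}\le1\big\}.
\]
\end{mainthm}

The structures we construct are in general not integrable, so these results do not produce new K\"ahler metrics. They show that the stability inequalities on $P$ are the only obstructions that survive when integrability is dropped.

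We first rewrite both equations as one first-order system: a path of structures has a \emph{potential}, which is a $1$-form, and we must prescribe it. This is done in three steps.
\begin{enumerate}
\item Near the non-free orbits, the implicit function theorem solves the system, because a small neighbourhood of these orbits has small volume.
\item We then solve the average of the system over the fibres of $\mu$. This is a linear equation for a positive matrix field on $P$, and it is the only step where stability is used.
\item What remains is a basic $1$-form. We create it by making $J$ rotate rapidly with small amplitude, in a direction that the divergence term of the potential does not see. The enclosed area then gives any desired term $c^2d\phi$.
\end{enumerate}

The rotation is Nash's spiral \cite{Nash}, in the form used by Gromov for symplectic immersions \cite{Gro}. The use of an underdetermined elliptic linearization goes back to \cite{FM,KW}. Flexibility results for the \emph{Riemannian} scalar curvature are in \cite{Loh} and, for almost K\"ahler metrics, in \cite{KS}. The duality between convex functions and positive matrix fields comes from Donaldson's toric work \cite{Don02}.

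\subsection{Notations}
Integrals on $M$ are taken against $\omega^n/n!$, and $\dv$ refers to this volume form. We use $d^c_Ju=-du\circ J$ and $\Lambda\omega=n$. Thus
\[
\Delta_J=\dv\grad_J=\Lambda dd^c_J,\qquad\grad_J\mu^a=-J\xi_a,\qquad\Lambda(d\mu^a\wedge\beta)=\beta(\xi_a).
\]
Repeated indices are summed. We write $\Mo$ for the set where $\T$ acts freely and $\Po$ for the interior of $P$. If $r=0$, then $\Mo=M$ and $\Po=P$ is a point. All functions, forms and vector fields on $M$ are $\T$-invariant unless stated otherwise. An invariant $1$-form is \emph{basic} if it vanishes on the $\xi_a$. A \emph{cut-off} is a function $\chi\in C_c^\infty(\Mo)$ with $0\le\chi\le1$. A map $Y:P\to\tor$ is \emph{rigid} if it is affine and $DY$ is skew-symmetric.

\subsection{Organisation of the paper}
Section \ref{s:prelim} collects facts on torus actions, and Section \ref{s:system} derives the first-order system. The three ingredients are established in Sections \ref{s:near} (non-free orbits), \ref{s:corr} (rotation) and \ref{s:aver} (averaged equation). Section \ref{s:proofs} proves the main results. Appendix \ref{s:app} contains two forms of the Poincar\'e lemma.

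\section{Preliminaries in Hamiltonian geometry}\label{s:prelim}

We use two classical results. First, $P$ is a convex polytope, the fibres of $\mu$ are connected, and every local minimum of a component $\langle\mu,\eta\rangle$ is a global one \cite{Ati}.

Second, there is a local normal form \cite{GS}. Let $p\in M$ have stabilizer $\T_p$, and split $\tor=\tor_p\oplus\mathfrak m$. Near the orbit of $p$, the manifold is equivariantly symplectomorphic to $\T\times_{\T_p}(\mathfrak m^*\times\C^k)$ near its zero section. Here $\T_p$ acts diagonally on $\C^k$ with weights $w_1,\dots,w_k\in\tor_p^*$. With $y\in\mathfrak m^*$ and $I_j=|z_j|^2/2$,
\begin{equation}\label{e:nf}
\mu=\mu(p)+y+\sum_jI_jw_j,\qquad
H_J(\eta,\eta)\asymp|\eta_{\mathfrak m}|^2+\sum_jI_j\langle w_j,\eta\rangle^2,
\end{equation}
where $\asymp$ means equality up to bounded factors. The volume form is the product of $dy\,dI$ and an invariant measure in the angular variables. We always use neighbourhoods defined by a convex condition on $(y,I)$.

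Since the action is effective, points with all $I_j>0$ belong to $\Mo$. Hence $\Mo$ is open, dense and of full measure. Put $C_p=\mathfrak m^*+\sum_j\R_{\ge0}w_j$. If $\eta$ is nonnegative on $C_p$, then $p$ is a local, hence global, minimum of $\langle\mu,\eta\rangle$. Therefore
\begin{equation}\label{e:cone}
P\subset\mu(p)+C_p .
\end{equation}
The interior of $C_p$ consists of the vectors $y+\sum c_jw_j$ with all $c_j>0$.

\begin{lemma}\label{l:fibres}
The map $\mu:\Mo\to\Po$ is a surjective submersion with connected fibres.
\end{lemma}

\begin{proof}
The $d\mu^a$ are independent on $\Mo$, so $\mu$ is a submersion there and $\mu(\Mo)\subset\Po$. Let $x\in\Po$ and $p\in\mu^{-1}(x)$. By \eqref{e:cone}, $0$ is interior to $C_p$. In the normal form, $\mu^{-1}(x)$ is cut out by the convex condition $y+\sum I_jw_j=0$, which has solutions with all $I_j>0$. These form a dense connected subset of the local fibre. So every point of the connected set $\mu^{-1}(x)$ has a neighbourhood in $\mu^{-1}(x)$ whose intersection with $\Mo$ is dense and connected. It follows that $\mu^{-1}(x)\cap\Mo$ is nonempty and connected.
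\end{proof}

For a function $u$ on $M$, we write $\mu_*u$ for the image of the measure $u\,\omega^n/n!$, and identify it with its density on $P$. If $u\in C_c^\infty(\Mo)$, then $\mu_*u\in C_c^\infty(\Po)$. By Lemma \ref{l:fibres}, for every compact subset of $\Po$ there is a nonnegative $\psi\in C_c^\infty(\Mo)$ with $\mu_*\psi=1$ on that subset.

\begin{lemma}\label{l:V}
Let $J\in\J$. Let $V_1,\dots,V_r$ be vector fields with $V_a=J\xi_a$ outside a compact set $Z\subset\Mo$, and suppose that $(\omega(\xi_a,V_b))$ is symmetric and positive definite on $\Mo$. Then there is a smooth path in $\J$, constant outside $Z$, from $J$ to some $J'$ such that $J'\xi_a-V_a$ is tangent to the orbits. In particular $H_{J'}=(\omega(\xi_a,V_b))$.
\end{lemma}

\begin{proof}
Put $V^t_a=(1-t)J\xi_a+tV_a$, $H^t_{ab}=\omega(\xi_a,V_b^t)$ and $\Omega^t_{ab}=\omega(V^t_a,V^t_b)$. On $\Mo$, the fields
\[
W_a^t=V_a^t-\tfrac12\big(\Omega^t(H^t)^{-1}\big)_{ab}\,\xi_b
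\]
satisfy $\omega(W^t_a,W^t_b)=0$ and $\omega(\xi_a,W^t_b)=H^t_{ab}$. Set $J_t\xi_a=W_a^t$ and $J_tW_a^t=-\xi_a$. The symplectic complement of the span of these $2r$ vectors is identified with $\ker d\mu/\mathrm{span}(\xi_a)$. On it, let $J_t$ be the complex structure induced by $J$. Then $J_t$ is compatible with $\omega$, and it equals $J$ for $t=0$ and outside $Z$.
\end{proof}

\section{The weighted equations as a first-order system}\label{s:system}

Tangent vectors to $\J$ at $J$ are the $g_J$-symmetric endomorphisms $A$ with $AJ=-JA$. Let $\nabla$ be the Levi-Civita connection of a fixed metric $g_{J_0}$, $J_0\in\J$. Define a $1$-form $\D_JA$ by
\begin{align}
(\D_JA)(X)&=\frac1{2\vv}\dv(\vv AX)+\frac14\tr(AJ\mathcal L_XJ)\label{e:D1}\\
&=\frac12\tr\big(u\mapsto(\nabla_uA)X\big)+\frac14\tr(AJ\nabla_XJ)+\frac12\,d\log\vv(AX),\label{e:D2}
\end{align}
for any vector field $X$, invariant or not. The two lines agree because $\mathcal L_XJ=\nabla_XJ-[\nabla X,J]$ and $JAJ=A$, which give $\tr(AJ\mathcal L_XJ)=\tr(AJ\nabla_XJ)-2\tr(A\nabla X)$. For $\vv=1$ this form appears in \cite{GST}.

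The \emph{potential} of a piecewise smooth path $(J_t)_{0\le t\le1}$ in $\J$ is the $1$-form
\[
\alpha=\int_0^1\D_{J_t}\dot J_t\,dt .
\]
Potentials add under concatenation of paths.

\begin{prop}\label{p:system}
If a path from $J$ to $J'$ has potential $\alpha$, then
\begin{gather}
\Ric_\vv(J')-\Ric_\vv(J)=d\alpha,\label{e:ric}\\
2\vv\,\alpha(\xi_a)=\dv\big(\vv(J'-J)\xi_a\big)=-\vv\,(\Delta_{J',\vv}-\Delta_{J,\vv})\mu^a,\label{e:mom}\\
\Scal_\vv(J')-\Scal_\vv(J)=2\Lambda d(\vv\alpha).\label{e:scal}
\end{gather}
\end{prop}

\begin{proof}
Let $\alpha_1$ be the potential for the weight $1$, so that $\alpha=\alpha_1-\frac12(d^c_{J'}-d^c_J)\log\vv$. Mohsen's formula \cite[Chapter 9]{Gau} states that the variation of $\Ric$ at $J$ in the direction $A$ is the exterior derivative of
\[
X\mapsto\tfrac12\tr\big(u\mapsto(\nabla^J_uA)X\big),
\]
where $\nabla^J$ is the Levi-Civita connection of $g_J$. Formula \eqref{e:D2} is also valid with $\nabla^J$ in place of $\nabla$. Its second term then vanishes, since $A$ is symmetric and $J\nabla^J_XJ$ is skew. So $\Ric(J')-\Ric(J)=d\alpha_1$, which gives \eqref{e:ric}. Equation \eqref{e:mom} follows from \eqref{e:D1} and $\mathcal L_{\xi_a}J_t=0$.

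For \eqref{e:scal}, use \eqref{e:mom} for the weight $1$ and the chain rule $\Delta_J\vv=\vv_{,a}\Delta_J\mu^a+\langle H_J,\Hess\vv\rangle$:
\begin{align*}
2\Lambda d(\vv\alpha)&=2\vv\Lambda d\alpha_1+2\vv_{,a}\alpha_1(\xi_a)-(\Delta_{J'}-\Delta_J)\vv\\
&=\vv\big(\Scal(J')-\Scal(J)\big)-2(\Delta_{J'}-\Delta_J)\vv+\langle H_{J'}-H_J,\Hess\vv\rangle.\qedhere
\end{align*}
\end{proof}

Multiplying \eqref{e:mom} by $Y_a(\mu)$ and integrating gives
\begin{equation}\label{e:varE}
2\int_M\vv\,Y_a(\mu)\,\alpha(\xi_a)=\E_{J'}(Y)-\E_J(Y).
\end{equation}

\begin{corollary}\label{c:nec}
The functional $\F_s$ is independent of $J$, and $\nu$ is independent of $J$, $\beta$ and $\vv$. The conditions in Theorems \ref{t:A} and \ref{t:B} are necessary.
\end{corollary}

\begin{proof}
The space $\J$ is path connected. By \eqref{e:scal}, integration by parts and \eqref{e:varE},
\[
\int_M\big(\Scal_\vv(J')-\Scal_\vv(J)\big)f(\mu)=-2\int_M\vv f_{,a}(\mu)\,\alpha(\xi_a)=\E_J(df)-\E_{J'}(df).
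\]
So $\F_s$ is independent of $J$.

A closed invariant $1$-form vanishes on $\xi_a$, because its value is constant and $\xi_a$ has zeros. So $\nu$ does not depend on $\beta$. By \eqref{e:ric} and \eqref{e:mom} it does not depend on $J$. Passing from the weight $1$ to $\vv$ adds $\frac12d^c_J\log\vv$ to $\beta$, and the resulting changes in the two terms of \eqref{e:nu} cancel.

If $\Scal_\vv(J)=s$, then $\F_s(f)=\E_J(df)$. If $\Ric_\vv(J)=\rho$, we may take $\beta=0$, and \eqref{e:E} gives $2\int_M\vv\langle\nu,Y(\mu)\rangle=\E_J(Y)$.
\end{proof}

\section{Solving near the non-free orbits}\label{s:near}

In this section we show that the potential can be prescribed freely near $M\setminus\Mo$.

\begin{prop}\label{p:near}
For every $J\in\J$ and every smooth $1$-form $\beta$, there is a path starting at $J$ whose potential equals $\beta$ outside a compact subset of $\Mo$.
\end{prop}

Fix $J$ and $p>2n$, so that $W^{1,p}\subset C^0$, and write $\D=\D_J$. By \eqref{e:D1},
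\[
\int_M\vv\,(\D A)(X)=\int_M\vv\tr(A\,\D^*X),\qquad\D^*X:=\tfrac14(J\mathcal L_XJ)^{\rm sym}.
\]
Let $\mathfrak k$ be the space of invariant vector fields with $\D^*X=0$. Let $\mathcal X$ be its $L^2$-orthogonal complement among invariant $W^{2,p}$ vector fields. Let $\mathcal Y$ be the space of invariant $L^p$ $1$-forms, paired with vector fields by $\int_M\vv\,\gamma(X)$.

For a tangent vector $A$ at $J$, the structure $J[A]:=Je^{-JA}$ is compatible with $\omega$, and $t\mapsto J[tA]$ has initial velocity $A$. Put $J_X=J[\D^*X]$, and let $\Psi(X)$ be the potential of the path $t\mapsto J[t\D^*X]$. By \eqref{e:D2},
\begin{equation}\label{e:quasi}
\Psi(X)=a(x,X,\nabla X)\,\nabla^2X+b(x,X,\nabla X)
\end{equation}
with smooth coefficients. Thus $\Psi:\mathcal X\to\mathcal Y$ is smooth, $\Psi(0)=0$ and $d\Psi(0)=\D\D^*$.

\begin{lemma}\label{l:ell}
The operator $\D\D^*$ is elliptic. The space $\mathfrak k$ is finite dimensional, and $\D\D^*$ maps $\mathcal X$ isomorphically onto the annihilator of $\mathfrak k$ in $\mathcal Y$.
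\end{lemma}

\begin{proof}
Up to terms of order zero, $J\mathcal L_XJ=-\big(\nabla X+J(\nabla X)J\big)$. So the symbol of $\D^*$ at a covector $\zeta$ sends $X$ to a nonzero multiple of the $J$-anti-invariant part of the symmetric product $\zeta\cdot X^\flat$. This is a multiple of the real part of the product of the complex linear forms $\zeta^{1,0}$ and $(X^\flat)^{1,0}$. It is nonzero if $\zeta$ and $X$ are. Hence $\D\D^*$ is elliptic. It is also symmetric and commutes with $\T$, and the rest is Fredholm theory.
\end{proof}

We will use the following consequence of Schauder theory. If an operator of the form \eqref{e:quasi} is elliptic at $X\in W^{2,p}$ and sends $X$ to a smooth form, then $X$ is smooth.

\begin{proof}[Proof of Proposition \ref{p:near}]
Since $\Mo$ is dense, there is a finite-dimensional space $\mathcal E$ of smooth $1$-forms, compactly supported in $\Mo$, which pairs perfectly with $\mathfrak k$. By Lemma \ref{l:ell} and the inverse function theorem, $(X,e)\mapsto\Psi(X)+e$ is a diffeomorphism between neighbourhoods of $0$ in $\mathcal X\times\mathcal E$ and in $\mathcal Y$.

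Since $\Mo$ has full measure, there is a cut-off $\chi$ making $\|(1-\chi)\beta\|_{L^p}$ as small as we wish. We may then solve $\Psi(X)+e=(1-\chi)\beta$, with $X$ so small in $C^1$ that the system is elliptic. So $X$ is smooth, and $\Psi(X)=\beta$ outside $\supp\chi\cup\supp e$.
\end{proof}

The next section needs the part of the cokernel that basic forms do not detect. Let $\mathfrak a\subset\mathfrak k$ be the subspace of fields tangent to the orbits on $\Mo$.

\begin{lemma}\label{l:vert}
Every $X\in\mathfrak a$ has the form $Y_a(\mu)\xi_a$ with $Y$ rigid. Consequently the potential of every path in $\J$ annihilates $\mathfrak a$.
\end{lemma}

\begin{proof}
On $\Mo$ write $X=Y_a\xi_a$ with invariant functions $Y_a$. Then $(\mathcal L_XJ)u=dY_a(u)J\xi_a-dY_a(Ju)\xi_a$. So $\D^*X=0$ means that
\begin{equation}\label{e:vert}
dY_a(u)\,g_J(\xi_a,u)+dY_a(Ju)\,g_J(J\xi_a,u)=0\qquad\text{for all }u.
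\end{equation}
Take $u=w+t\xi_b$ with $w\in\ker d\mu$. The second term vanishes, and the coefficient of $t$ in the first is $dY_a(w)(H_J)_{ab}$. Thus $dY_a(w)=0$. By Lemma \ref{l:fibres}, $Y$ is a smooth function of $\mu$.

Now \eqref{e:vert} reads $Y_{a,b}(p_aq_b+p_bq_a)=0$, where $p_a=g_J(\xi_a,u)$ and $q_a=g_J(J\xi_a,u)$ are arbitrary. So $DY$ is skew-symmetric on $\Po$. This is the Euclidean Killing equation, and it forces $Y$ to be rigid. For rigid $Y$ we have $\E_{J'}(Y)=0$ for all $J'$, and the last claim follows from \eqref{e:varE}.
\end{proof}

\section{Corrugations}\label{s:corr}

This section contains the flexibility statement. It is the only place where $n\ge2$ is used.

\begin{prop}\label{p:flex}
Let $J\in\J$, and let $\beta$ be a smooth basic $1$-form with compact support in $\Mo$. Then $\beta$ is the potential of a path starting at $J$. The endpoint can be taken arbitrarily $C^0$-close to $J$.
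\end{prop}

We start with one elementary term. Let $U\subset\Mo$ be the preimage of a coordinate ball in $\Mo/\T$, and let $\phi$ be a function on $U$ with $d\phi\neq0$. Define $X_\phi$ by $\omega(X_\phi,\cdot)=-d\phi$.

Let $\mathcal Z\to U$ be the bundle of compatible complex structures on the tangent spaces. For $(x,J)\in\mathcal Z$, the $g_J$-orthogonal complement of $X_\phi$ and $JX_\phi$ has complex dimension $n-1\ge1$. As $\mathcal Z/\T$ is contractible, we can choose a unit vector $e(x,J)$ in this complement, smoothly and equivariantly.

Regard $T_xM$ as a complex vector space by means of $J$. For $z\in\C$ define $A_z$ by $A_z(we)=z\bar w\,e$ for $w\in\C$, and $A_z=0$ on $(\C e)^\perp$. Set
\[
F(x,J,z):=Je^{A_z}.
\]
This is a compatible complex structure, and $F(x,J,0)=J$. The endomorphism $F-J$ takes values in $\C e$, on which $d\phi$ vanishes. Hence
\begin{equation}\label{e:key}
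d\phi\circ F(x,J,z)=d\phi\circ J\qquad\text{for all }z.
\end{equation}

Given $J\in\J$, a real function $c\in C_c^\infty(U)$ and $\lambda\ge1$, consider the path
\begin{equation}\label{e:spiral}
J_t=F(x,J,tz),\qquad z=2\lambda^{-1/2}c\,e^{-i\lambda\phi},
\end{equation}
extended by $J$ outside $U$. We call it a \emph{corrugation}.

\begin{lemma}\label{l:corr}
The potential of \eqref{e:spiral} is
\[
c^2d\phi+\lambda^{-1/2}\,\mathcal R\big(x,J,c,dc,e^{i\lambda\phi},\lambda^{-1/2};\nabla J\big).
\]
Here $\mathcal R$ is a fixed smooth function of its arguments, including at $\lambda^{-1/2}=0$. It is affine in $\nabla J$, and it vanishes where $c$ and $dc$ vanish.
\end{lemma}

\begin{proof}
By \eqref{e:D2}, the potential evaluated on $X$ is
\[
\frac12\tr\big(u\mapsto(\nabla_u(J_1-J))X\big)+\frac14\int_0^1\tr(\dot J_tJ_t\nabla_XJ_t)\,dt+\frac12\,d\log\vv\big((J_1-J)X\big).
\]
Expand the derivatives by the chain rule, using
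\[
dz=2\lambda^{-1/2}e^{-i\lambda\phi}dc-i\lambda z\,d\phi .
\]
The terms without $dz$ are affine in $\nabla J$ and vanish identically for $z=0$. They are therefore of the form $\lambda^{-1/2}\mathcal R$, and so are the terms containing $dc$. It remains to treat the terms coming from $-i\lambda z\,d\phi$.

In the first summand this term is $\frac\lambda2\,d\phi\big((\partial_zF\cdot(-iz))X\big)$, where $\partial_zF$ is the real differential in the variable $z$. It vanishes by \eqref{e:key}.

In the second summand it is
\[
\frac\lambda4\,d\phi(X)\int_0^1t\,\tr\big((\partial_zF\cdot z)\,F\,(\partial_zF\cdot(-iz))\big)\,dt,
\]
with $F$ and $\partial_zF$ evaluated at $(x,J,tz)$. At the origin $\partial_zF\cdot z=JA_z$. Also $A_zA_{z'}$ is multiplication by $z\bar z'$ on $\C e$. Hence
\[
\tr(JA_z\,J\,JA_{z'})=-\tr(JA_zA_{z'})=2\operatorname{Im}(z\bar z'),
\]
which equals $2|z|^2$ for $z'=-iz$. The term is thus $\frac\lambda4\big(|z|^2+O(|z|^3)\big)d\phi$, where $O(|z|^3)$ is a smooth function vanishing to third order at $z=0$. Since $\lambda|z|^2=4c^2$, this has the required form.
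\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flex}]
\emph{Step 1: a model equation.} A field in $\mathfrak k$ annihilated by all basic forms with compact support in $\Mo$ lies in $\mathfrak a$. So there are such forms $\beta_1,\dots,\beta_l$ giving a basis of $(\mathfrak k/\mathfrak a)^*$. Put $\beta_y=\beta+\sum y_i\beta_i$ for $y\in\R^l$. Let $\mathcal Y_0\subset\mathcal Y$ be the annihilator of $\mathfrak a$.

By Lemma \ref{l:vert} and the density of smooth fields, the map
\[
\Phi(X,y):=\Psi(X)+\beta_y
\]
takes values in $\mathcal Y_0$. We have $\Phi(0,0)=\beta$. By Lemma \ref{l:ell}, $d\Phi(0,0):\mathcal X\times\R^l\to\mathcal Y_0$ is an isomorphism.

\emph{Step 2: decomposition.} A partition of unity on $\Mo/\T$ writes $\beta_y$ as a finite sum of terms $f_y\,d\phi$. Here $\phi$ is a coordinate function on a set $U$ as above, and $f_y$ is affine in $y$ and supported in a fixed compact subset of $U$. Let $\chi\in C_c^\infty(U)$ equal $1$ on that subset, and let $C$ be large. For $|y|\le1$,
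\[
f_y\,d\phi=\big(\chi\sqrt{C+f_y}\big)^2d\phi+\big(\chi\sqrt C\big)^2d(-\phi).
\]
Thus $\beta_y=\sum_{k=1}^Lc_k(y)^2d\phi_k$, with $c_k(y)\in C_c^\infty(U_k)$ smooth in $y$.

\emph{Step 3: the true equation.} Follow the path from $J$ to $J_X$, and then apply successively the corrugations with data $(c_k(y),\phi_k,\lambda_k)$, $k=1,\dots,L$. Let $J^{(k)}(X,y)$ be the structure reached after the $k$-th one, with $J^{(0)}=J_X$. Let $\Phi_\lambda(X,y)$ be the potential of the whole path. It lies in $\mathcal Y_0$, again by Lemma \ref{l:vert}. By Lemma \ref{l:corr},
\[
\Phi_\lambda-\Phi=\sum_k\lambda_k^{-1/2}\,\mathcal R_k\big(x,J^{(k-1)},c_k,dc_k,e^{i\lambda_k\phi_k},\lambda_k^{-1/2};\nabla J^{(k-1)}\big).
\]

Fix a small ball $B$ around $(0,0)$. Once $\lambda_1,\dots,\lambda_{k-1}$ are chosen, the map $J^{(k-1)}:B\to W^{1,p}$ is $C^1$, bounded, and has bounded derivative. Since $\mathcal R_k$ is affine in $\nabla J$ and $W^{1,p}\subset C^0$, the $k$-th summand is $O(\lambda_k^{-1/2})$ in $C^1(B,L^p)$. Choosing $\lambda_1\ll\dots\ll\lambda_L$, we make $\Phi_\lambda$ arbitrarily close to $\Phi$ in $C^1(B,\mathcal Y_0)$. By Step 1 and the contraction principle, the equation
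\[
\Phi_\lambda(X,y)=\beta
\]
then has a solution arbitrarily close to $(0,0)$.

\emph{Step 4: regularity.} With $y$ and the $\lambda_k$ fixed, $\Phi_\lambda$ has the form \eqref{e:quasi} in $X$. The coefficient of $\nabla J_X$ in $\nabla J^{(k-1)}$ is a product of the derivatives $\partial_JF$, and is bounded independently of the $\lambda_k$. So the principal coefficients of $\Phi_\lambda$ and $\Psi$ differ pointwise by $O(\sum\lambda_k^{-1/2})$. The system is therefore elliptic, and $X$ is smooth. Finally, $J^{(L)}-J=O\big(\|X\|_{C^1}+\sum\lambda_k^{-1/2}\big)$ in $C^0$.
\end{proof}

\section{The averaged equation}\label{s:aver}

We now bring in stability. For a bounded function $\chi\ge0$ on $M$, put
\[
\HH_\chi:=\mu_*(\chi\,\vv H_J),\qquad\HH:=\HH_1 .
\]
These are measures on $P$ with values in nonnegative symmetric matrices, and $\E_J(Y)=\langle\HH,DY\rangle$. If $\chi$ is a cut-off, then $\HH_\chi$ is smooth, compactly supported in $\Po$, and positive definite on $\mu(\{\chi>0\})$.

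Let $\mathcal V$ be one of the two spaces
\[
\{\Hess f:f\in C^\infty(P)\},\qquad\{(DY)^{\rm sym}:Y\in C^\infty(P,\tor)\}.
\]

\begin{prop}\label{p:aver}
Let $J\in\J$ and $\delta\in(0,1)$. Let $K_0$ be a smooth symmetric matrix field with compact support in $\Po$, such that
\[
\langle K_0+(1-\delta)\HH,Q\rangle\ge0\qquad\text{for all nonnegative }Q\in\mathcal V.
\]
Then there is a path from $J$ to some $J'$, constant outside a compact subset of $\Mo$, such that $\mu_*(\vv H_{J'})-\HH-K_0$ annihilates $\mathcal V$.
\end{prop}

Duality will provide a solution which is only a measure on $P$. We smooth it and move it away from $\partial P$ with the following operators. Fix a closed ball $\mathbb B\subset\Po$ and a smooth probability density $\varrho$ supported in $\mathbb B$. For a continuous matrix field $Q$ on $P$, set
\[
(\A_\eps Q)(x)=\int Q\big((1-\eps)x+\eps b\big)\varrho(b)\,db .
\]
This preserves $\mathcal V$. Let $\A_\eps$ act on measures by duality. It then sends every measure to a smooth density with compact support in $\Po$, and it preserves positivity. If $K$ is smooth with compact support in $\Po$, then $\A_\eps K\to K$ uniformly as $\eps\to0$, and the supports shrink to $\supp K$.

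The difficulty is to compare $\A_\eps\HH$ with $\HH$, which degenerates along $\partial P$.

\begin{lemma}\label{l:shift}
There is $C>0$ with the following property. Let $\chi$ be a cut-off equal to $1$ near a compact set $Z\subset\Mo$. For every small $\eps>0$ there is a compact set $Z'\subset\Mo\setminus Z$ such that $\A_\eps\HH_{1-\chi}\le C\,\HH_{\mathbf 1_{Z'}}$.
\end{lemma}

\begin{proof}
Let $p\in M$. By \eqref{e:cone}, $\mathbb B-\mu(p)$ is a compact subset of the interior of $C_p$. By a partition of unity, there are smooth functions $\bar y(w)\in\mathfrak m^*$ and $c_j(w)>0$ on that interior with $w=\bar y(w)+\sum c_j(w)w_j$.

For $b\in\mathbb B$, define a map $S_{\eps,b}$ on a small normal form neighbourhood $U$ of the orbit of $p$, away from the null set $\prod z_j=0$. It keeps the angular variables fixed, and acts by
\[
(y,I)\longmapsto\big(y+\eps\,\bar y(b-\mu),\ I+\eps\,c(b-\mu)\big).
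\]
For small $\eps$, and uniformly in $b$, it has the following properties.
\begin{itemize}
\item $\mu\circ S_{\eps,b}=(1-\eps)\mu+\eps b$.
\item It is injective with Jacobian at least $\frac12$, being $C^1$-close to the identity in $(y,I)$.
\item $\vv H_J\le C\,(\vv H_J)\circ S_{\eps,b}$, by \eqref{e:nf}, because the $I_j$ increase.
\item It moves points by $O(\sqrt\eps)$, and its image lies in $\{I_j\ge\eps/C\text{ for all }j\}$.
\end{itemize}
By the last property, the images of $U\cap\supp(1-\chi)$, for $b\in\mathbb B$, lie in one compact set $Z_U\subset\Mo\setminus Z$. For $Q\ge0$, the first three properties and a change of variables give
\[
\int_U(1-\chi)\,\vv\,\big\langle H_J,Q((1-\eps)\mu+\eps b)\big\rangle\le2C\int_{Z_U}\vv\,\langle H_J,Q(\mu)\rangle .
\]
Average over $b$, and sum over a finite cover of $M$ by such sets $U$.
\end{proof}

Averaging over several scales removes the constant $C$.

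\begin{lemma}\label{l:mean}
For all $\theta,\eps_0>0$ there are a cut-off $\chi$ and an arithmetic mean $\A$ of finitely many $\A_\eps$, with $\eps<\eps_0$, such that $\A\HH\le(1+\theta)\HH_\chi$.
\end{lemma}

\begin{proof}
Choose an integer $L$ with $C/L\le\theta/2$. We construct disjoint compact sets $Z_1,\dots,Z_L\subset\Mo$ by induction. Let $\chi_i$ be a cut-off equal to $1$ near $Z_1\cup\dots\cup Z_{i-1}$. Let $\chi_i^+$ be a cut-off equal to $1$ on $\supp\chi_i$. Then $\HH_{\chi_i^+}$ is positive definite on $\supp\HH_{\chi_i}$. For small $\eps_i$ we therefore have
\[
\A_{\eps_i}\HH_{\chi_i}\le(1+\theta/2)\HH_{\chi_i^+},\qquad
\A_{\eps_i}\HH_{1-\chi_i}\le C\,\HH_{\mathbf 1_{Z_i}},
\]
where $Z_i$ is given by Lemma \ref{l:shift}. Put $\A=\frac1L\sum\A_{\eps_i}$, and let $\chi$ equal $1$ on all the $Z_i$ and all the $\supp\chi_i^+$. Since the $Z_i$ are disjoint, $\A\HH\le(1+\theta/2+C/L)\HH_\chi$.
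\end{proof}

\begin{proof}[Proof of Proposition \ref{p:aver}]
The space $\mathcal V$ contains the identity matrix, which is interior to the cone of nonnegative continuous matrix fields on $P$. By the M.~Riesz extension theorem, there is a nonnegative matrix-valued measure $N$ on $P$ such that $N-K_0-(1-\delta)\HH$ annihilates $\mathcal V$.

Put $\theta=\delta/3$. Take a cut-off $\chi_0$ with $\HH_{\chi_0}$ positive definite on $\supp K_0$. Then take $\eps_0$ such that $K_0-\A_\eps K_0\ge-\theta\HH_{\chi_0}$ for all $\eps<\eps_0$. Let $\A$ and $\chi$ be given by Lemma \ref{l:mean}, and enlarge $\chi$ so that $\chi\ge\chi_0$. The matrix field
\[
K:=\A N-(1-\delta)\A\HH+K_0-\A K_0
\]
is smooth with compact support in $\Po$, and $K-K_0$ annihilates $\mathcal V$. Moreover
\[
K\ge-\big((1-\delta)(1+\theta)+\theta\big)\HH_\chi\ge-(1-\theta)\HH_\chi .
\]
So $K^+:=K+(1-\theta)\HH_\chi$ is nonnegative. Choose a nonnegative $\psi\in C_c^\infty(\Mo)$ with $\mu_*\psi=1$ on $\supp K^+$, and set
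\[
H':=\big(1-(1-\theta)\chi\big)H_J+\vv^{-1}\psi\,K^+(\mu).
\]
This is positive definite on $\Mo$ and equals $H_J$ outside a compact subset of $\Mo$. It satisfies $\mu_*(\vv H')=\HH+K$. Lemma \ref{l:V}, applied to $V_a=(H'H_J^{-1})_{ab}J\xi_b$, gives the path, with $H_{J'}=H'$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

By Corollary \ref{c:nec}, only sufficiency remains to be shown in Theorems \ref{t:A} and \ref{t:B}. Both stability conditions persist when $J$ is replaced by another element of $\J$, with a new constant $\delta$. We keep the letter $J$ for the structure reached after each step.

\subsection{Prescribing the weighted scalar curvature}

\begin{proof}[Proof of Theorem \ref{t:A}]
\emph{Step 1.} Taking $f=\pm1$ in \eqref{e:stabA} shows that $s-\Scal_\vv(J)$ has zero integral. So it equals $\Delta_Ju=2\Lambda d(\vv\beta)$ for some function $u$, where $\beta=d^c_Ju/(2\vv)$. By Proposition \ref{p:near} and \eqref{e:scal}, we may assume that $\Scal_\vv(J)-s$ has compact support in $\Mo$.

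\emph{Step 2.} The density $\mu_*(\Scal_\vv(J)-s)$ belongs to $C_c^\infty(\Po)$. By \eqref{e:stabA} it annihilates affine functions. Lemma \ref{l:eucl} gives $K_0$ such that
\[
\F_s(f)=\langle K_0+\HH,\Hess f\rangle\qquad\text{for all }f\in C^\infty(P).
\]
Now \eqref{e:stabA} is the hypothesis of Proposition \ref{p:aver} for the space of Hessians. After changing $J$ on a compact subset of $\Mo$, we have $\F_s(f)=\E_J(df)$ for all $f$. This means that $\mu_*(\Scal_\vv(J)-s)=0$.

\emph{Step 3.} By Lemma \ref{l:vertdiv}, $s-\Scal_\vv(J)=\dv W$, where $W$ has compact support in $\Mo$ and $d\mu(W)=0$. The form $\beta=\omega(W,\cdot)/(2\vv)$ is basic, and
\[
2\Lambda d(\vv\beta)=\Lambda\mathcal L_W\omega=\dv W.
\]
By Proposition \ref{p:flex}, $\beta$ is the potential of a path from $J$ to some $J'$. By \eqref{e:scal}, $\Scal_\vv(J')=s$.
\end{proof}

For a circle action the criterion is explicit. Write $P=[a,b]$, and set
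\[
\Theta(t):=\int_{\{\mu>t\}}\Big(\big(\Scal_\vv(J)-s\big)(\mu-t)-\vv\,\Delta_{J,\vv}\mu\Big).
\]
On ruled manifolds this is, up to normalization, the extremal polynomial of \cite{ACGT08}. It is known to take negative values for some ruled surfaces, so the obstruction does occur.

\begin{corollary}\label{c:circle}
Let $\T=S^1$. The equation $\Scal_\vv(J)=s$ has a solution in $\J$ if and only if $\F_s$ vanishes on affine functions and $\Theta>0$ on $(a,b)$.
\end{corollary}

\begin{proof}
Assume that $\F_s$ vanishes on affine functions. Taylor's formula and \eqref{e:E} give
\[
\F_s(f)=\int_a^b\Theta f'',\qquad\E_J(df)=\int_a^bhf'',\qquad h(t):=-\int_{\{\mu>t\}}\vv\,\Delta_{J,\vv}\mu .
\]
Both $\Theta$ and $h$ are continuous, so $\Theta$ is independent of $J$. The function $h$ is the density of $\HH$, hence positive on $(a,b)$. For $J$ as in Step 1 above, $\Theta=h$ near $a$ and near $b$. So $\Theta\ge\delta h$ for some $\delta>0$ if and only if $\Theta>0$ on $(a,b)$.
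\end{proof}

\subsection{Prescribing the weighted Ricci form}

\begin{proof}[Proof of Theorem \ref{t:B}]
Write $\rho=\Ric_\vv(J)+d\beta$. Whenever we move $J$ along a path with potential $\alpha$, we replace $\beta$ by $\beta-\alpha$. By \eqref{e:ric} this preserves the identity, and our aim is to reach $\beta=0$.

\emph{Step 1.} By Proposition \ref{p:near}, we may assume that $\beta$ has compact support in $\Mo$.

\emph{Step 2.} Put $m^a=\mu_*(2\vv\,\beta(\xi_a))\in C_c^\infty(\Po)$. By \eqref{e:E} and \eqref{e:nu},
\begin{equation}\label{e:m}
2\int_M\vv\,\langle\nu,Y(\mu)\rangle=\E_J(Y)+\int_P\langle m,Y\rangle\,dx .
\end{equation}
If $Y$ is rigid, then $\pm Y$ are monotone, so \eqref{e:stabB} shows that $m$ annihilates $Y$. Lemma \ref{l:eucl} gives $K_0$ with $\int_P\langle m,Y\rangle\,dx=\langle K_0,DY\rangle$ for all $Y$. By \eqref{e:stabB}, Proposition \ref{p:aver} applies to the space of the $(DY)^{\rm sym}$. For the resulting structure, the left side of \eqref{e:m} equals $\E_J(Y)$ for all $Y$. The new form $\beta$ still has compact support in $\Mo$, and it has $m=0$.

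\emph{Step 3.} By Lemma \ref{l:vertdiv}, $2\vv\,\beta(\xi_a)=\dv(\vv W_a)$, where the $W_a$ have compact support in $\Mo$ and $d\mu(W_a)=0$. Apply Lemma \ref{l:V} to $V_a=J\xi_a+W_a$. Invariant fields tangent to the orbits have zero divergence. So \eqref{e:mom} shows that the potential of this path satisfies $\alpha(\xi_a)=\beta(\xi_a)$.

The new form $\beta$ is basic, with compact support in $\Mo$. Proposition \ref{p:flex} reduces it to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:C}]
Take $\T$ trivial and $\vv=1$, so that every $1$-form is basic and $\Mo=M$. Let $J$ be any compatible structure. For (1), write $\rho-\Ric(J)=d\beta$. For (2), choose $\beta$ such that $\Scal(J)+2\Lambda d\beta$ is constant. In both cases apply Propositions \ref{p:flex} and \ref{p:system}.
\end{proof}

The map $\nu$ is a moment map for $\rho$, because $-\frac12\Delta_J\mu$ is a moment map for $\Ric(J)$ \cite{Lej}. So for $\rho=\omega$ the difference $\nu-\mu$ is constant, and we can indeed normalize $\nu=\mu$.

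\begin{proof}[Proof of Corollary \ref{c:D}]
Taking $Y$ constant in \eqref{e:stabB} shows that $\int_M\vv\mu=0$ is necessary. Conversely, assume that the measure $\sigma=\mu_*\vv$ has barycentre $0$. Put
\[
q_Y(x,x')=\langle x-x',Y(x)-Y(x')\rangle,\qquad\mathbf N(Y)=\iint|q_Y|\,d\sigma\,d\sigma .
\]
If $Y$ is monotone, then $q_Y\ge0$, and so $\mathbf N(Y)=2\sigma(P)\int_M\vv\langle\mu,Y(\mu)\rangle$. By Theorem \ref{t:B}, it suffices to show that $|\E_J(Y)|\le C\,\mathbf N(Y)$ for all $Y$.

For $w\in\tor^*$, choose an affine function $\ell_w$ with $\int\ell_w\,d\sigma=0$ and $\int x\,\ell_w\,d\sigma=w$. Then
\[
\int q_Y(x,x')\,\ell_w(x')\,d\sigma(x')=-\langle w,Y(x)\rangle+(\text{an affine function of }x).
\]
So there is an affine map $R$ with $\|Y-R\|_{L^1(\sigma)}\le C\,\mathbf N(Y)$. Both $\mathbf N$ and $\E_J$ are bounded on $L^1(\sigma)$, the latter by \eqref{e:E}. On affine maps, $\mathbf N(R)$ is a norm of $(DR)^{\rm sym}$, and $\E_J(R)$ depends only on $(DR)^{\rm sym}$. Hence
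\[
|\E_J(Y)|\le C\big(\mathbf N(R)+\|Y-R\|_{L^1(\sigma)}\big)\le C'\,\mathbf N(Y).
\]

For the last claim, let $\eta\in\tor\setminus\{0\}$. At a minimum point of $\langle\mu,\eta\rangle$ the field $\eta$ vanishes, so \eqref{e:nu} gives $\langle\mu,\eta\rangle=-\frac12\Delta_J\langle\mu,\eta\rangle$ there. The Hessian at this point is nonnegative. It is also nonzero, since a nontrivial Killing field cannot vanish together with its derivative. So the minimum is negative, and $0\in\Po$. Therefore $\xi\mapsto\int_Me^{\langle\mu,\xi\rangle}$ is proper and strictly convex, and it has exactly one critical point.
\end{proof}

\subsection{The infimum of the Calabi functional}

\begin{proof}[Proof of Theorem \ref{t:E}]
For convex $f$ we have $\F_s(f)\ge-\|\Scal_\vv(J)-s\|_{L^2}\|f(\mu)\|_{L^2}$. This gives the inequality $\ge$.

For the converse, let $d$ be the infimum, and assume $d>0$. By Theorem \ref{t:A}, the set $\mathcal S=\Scal_\vv(\J)$ is convex. It is also stable under adding smooth functions $u$ with $\mu_*u=0$. Projecting $s$ to the $L^2$-closure of $\mathcal S$, we find an invariant $h$ with $\|h\|_{L^2}=1$ and
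\begin{equation}\label{e:sep}
\int_M\big(\Scal_\vv(J')-s\big)h\le-d\qquad\text{for all }J'\in\J .
\end{equation}
Thus $h$ is orthogonal to all $u\in C_c^\infty(\Mo)$ with $\mu_*u=0$. Apply this to $u=u_1-\psi\cdot(\mu_*u_1)\circ\mu$, where $u_1\in C_c^\infty(\Mo)$ is arbitrary and $\mu_*\psi=1$ on $\supp\mu_*u_1$. We get $h=f(\mu)$ for some $f\in L^1_{\rm loc}(\Po)$.

Fix $J$, and put $C_0=-d-\int_M(\Scal_\vv(J)-s)h\ge0$. Suppose that $J'=J$ outside a compact subset of $\Mo$, and put $K=\mu_*(\vv H_{J'})-\HH$. Since $\F_s$ is independent of $J$, we have
\[
\mu_*\big(\Scal_\vv(J')-\Scal_\vv(J)\big)=-\partial_a\partial_bK_{ab}.
\]
So \eqref{e:sep} gives $-\langle K,\Hess f\rangle\le C_0$ in the sense of distributions.

As in the proof of Proposition \ref{p:aver}, we can realize any smooth $K\ge0$ with compact support in $\Po$. Hence $f$ is convex on $\Po$. We can also realize $K=-t\HH_\chi$ for any cut-off $\chi$ and any $t\in(0,1)$. Hence $\langle\HH_\chi,\Hess f\rangle\le C_0$.

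Let $\A$ and $\chi$ be given by Lemma \ref{l:mean}, and apply $\A$ to the function $f$. Then $\A f$ is smooth and convex on $P$, and $\Hess\A f\le\A\Hess f$. So
\[
\E_J(d\A f)\le\langle\A\HH,\Hess f\rangle\le(1+\theta)C_0 .
\]
By convexity $|\A_\eps f|\le|f|+C$, so $(\A f)(\mu)\to h$ in $L^2$ as $\eps_0\to0$. Therefore $\limsup\F_s(\A f)\le-d+\theta C_0$. Letting $\theta\to0$ finishes the proof.
\end{proof}

\appendix
\section{Two divergence lemmas}\label{s:app}

On a connected oriented manifold with a volume form, a smooth compactly supported function of zero integral is the divergence of a compactly supported vector field. We need two variants of this fact.

\begin{lemma}\label{l:eucl}
\begin{enumerate}
\item Suppose that $u\in C_c^\infty(\Po)$ annihilates affine functions. Then there is a smooth symmetric matrix field $K_0$, compactly supported in $\Po$, with $\int uf\,dx=\langle K_0,\Hess f\rangle$ for all $f$.
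\item Suppose that $m\in C_c^\infty(\Po,\tor^*)$ annihilates rigid maps. Then there is such a field $K_0$ with $\int\langle m,Y\rangle\,dx=\langle K_0,DY\rangle$ for all $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the fields below have compact support in $\Po$.

(1) Write $u=\partial_aV_a$. Then $\int V_a=-\int x_au=0$, so $V_a=\partial_bB_{ab}$. Take $K_0=B^{\rm sym}$.

(2) Testing on constant maps gives $m^a=-\partial_bB_{ab}$. Testing on skew-symmetric linear maps gives $\int B^{\rm skew}=0$. So $B^{\rm skew}_{ab}=\partial_cG_{abc}$ with $G_{abc}=-G_{bac}$. Belinfante's symmetrization
\[
(K_0)_{ab}=B^{\rm sym}_{ab}+\partial_c(G_{acb}+G_{bca})
\]
satisfies $\partial_b(K_0)_{ab}=\partial_bB_{ab}$.
\end{proof}

\begin{lemma}\label{l:vertdiv}
If $u\in C_c^\infty(\Mo)$ and $\mu_*u=0$, then $u=\dv W$ for an invariant vector field $W$ with compact support in $\Mo$ and $d\mu(W)=0$.
\end{lemma}

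\begin{proof}
It suffices to work on $\Mo/\T$ with the induced volume form, and then lift $W$. By Lemma \ref{l:fibres}, the induced map to $\Po$ is a submersion with connected fibres.

Call a \emph{box} an open set that the submersion identifies with the product of an open subset of $\Po$ and a ball. On a box the statement is the fact recalled above, with parameters. Any two points of a fibre lie in a common box, namely a neighbourhood of an arc joining them in the fibre.

Given $x\in\Po$, cover the part of $\supp u$ above $x$ by finitely many boxes, all containing one fixed point of the fibre. Let $O$ be a small neighbourhood of $x$. Above $O$, these boxes cover $\supp u$, and they all contain the support of one function $\psi$ with $\mu_*\psi=1$ on $O$. By a partition of unity on $\Po$, we may assume that $u$ is supported above $O$.

Write $u=\sum u_i$, with $u_i$ supported in the $i$-th box. Since $\sum\mu_*u_i=0$,
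\[
u=\sum_i\big(u_i-\psi\cdot(\mu_*u_i)\circ\mu\big).
\]
Each summand is supported in a box and has zero fibre integrals, so it has the required form.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGT08} V. Apostolov, D. Calderbank, P. Gauduchon and C. T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III}, Invent. Math. 173 (2008).

\bibitem{ACGT11} V. Apostolov, D. Calderbank, P. Gauduchon and C. T{\o}nnesen-Friedman, \emph{Extremal K\"ahler metrics on projective bundles over a curve}, Adv. Math. 227 (2011).

\bibitem{AD} V. Apostolov and T. Dr\u aghici, \emph{The curvature and the integrability of almost-K\"ahler manifolds: a survey}, Fields Inst. Commun. 35 (2003).

\bibitem{AM} V. Apostolov and G. Maschler, \emph{Conformally K\"ahler, Einstein--Maxwell geometry}, J. Eur. Math. Soc. 21 (2019).

\bibitem{Ati} M. Atiyah, \emph{Convexity and commuting Hamiltonians}, Bull. London Math. Soc. 14 (1982).

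\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, preprint (2025).

\bibitem{CC} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (I), (II)}, J. Amer. Math. Soc. 34 (2021).

\bibitem{DV} A. Della Vedova, \emph{Special homogeneous almost complex structures on symplectic manifolds}, J. Symplectic Geom. 17 (2019).

\bibitem{DJL1} E. Di Nezza, S. Jubert and A. Lahdili, \emph{Weighted cscK metrics (I): a priori estimates}, arXiv preprint (2024).

\bibitem{DJL2} E. Di Nezza, S. Jubert and A. Lahdili, \emph{Weighted cscK metric (II): the continuity method}, arXiv:2503.22183.

\bibitem{Don97} S. Donaldson, \emph{Remarks on gauge theory, complex geometry and 4-manifold topology}, in Fields Medallists' Lectures, World Scientific, 1997.

\bibitem{Don02} S. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).

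\bibitem{Don05} S. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. 70 (2005).

\bibitem{FM} A. Fischer and J. Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. 42 (1975).

\bibitem{Fuj} A. Fujiki, \emph{Moduli space of polarized algebraic manifolds and K\"ahler metrics}, Sugaku Expositions 5 (1992).

\bibitem{GST} O. Garc\'ia-Prada, D. Salamon and S. Trautwein, \emph{Complex structures, moment maps, and the Ricci form}, Asian J. Math. 24 (2020).

\bibitem{Gau} P. Gauduchon, \emph{Calabi's extremal K\"ahler metrics: an elementary introduction}, lecture notes.

\bibitem{Gro} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Symplectic techniques in physics}, Cambridge University Press, 1984.

\bibitem{HL} J. Han and Y. Liu, \emph{On the existence of weighted-cscK metrics}, arXiv preprint (2024).

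\bibitem{JP} S. Jubert and C.-M. Pan, \emph{Extremal Sasaki manifolds and weighted K-stability}, arXiv:2610.10216.

\bibitem{KW} J. Kazdan and F. Warner, \emph{Scalar curvature and conformal deformation of Riemannian structure}, J. Differential Geom. 10 (1975).

\bibitem{KL} J. Keller and M. Lejmi, \emph{On the lower bounds of the $L^2$-norm of the Hermitian scalar curvature}, J. Symplectic Geom. 18 (2020).

\bibitem{KS} J. Kim and C. Sung, \emph{Scalar curvature functions of almost-K\"ahler metrics}, J. Geom. Anal. 26 (2016).

\bibitem{Lah} A. Lahdili, \emph{K\"ahler metrics with constant weighted scalar curvature and weighted K-stability}, Proc. London Math. Soc. 119 (2019).

\bibitem{Leg} E. Legendre, \emph{A note on extremal toric almost K\"ahler metrics}, in Moduli of K-stable varieties, Springer, 2019.

\bibitem{Lej} M. Lejmi, \emph{Extremal almost-K\"ahler metrics}, Internat. J. Math. 21 (2010).

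\bibitem{Loh} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. 142 (1995).

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{Sze} G. Sz\'ekelyhidi, \emph{Optimal test-configurations for toric varieties}, J. Differential Geom. 80 (2008).

\bibitem{Tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem{Ver} C. Vernier, \emph{Almost-K\"ahler smoothings of compact complex surfaces with $A_1$ singularities}, J. Symplectic Geom. 18 (2020).

\bibitem{WZ} X.-J. Wang and X. Zhu, \emph{K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. 188 (2004).

\end{thebibliography}

\end{document}
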